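\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\bfm}{\mathbf m}
\newcommand{\free}[1]{e^{i#1\partial_x^2}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Center-stable manifolds in the energy space]{Center-stable manifolds in the energy space for all monic supercritical NLS in one dimension}
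\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{NLS}
i\partial_t\psi+\partial_x^2\psi=-|\psi|^{2\sigma}\psi,\qquad x\in\R,\quad \sigma>2,
\end{equation}
with data in $H^1(\R)$. No symmetry and no spatial decay are assumed. The standing waves are $e^{it\alpha^2}\phi_\alpha$, where
\[
\phi(x)=(\sigma+1)^{\frac1{2\sigma}}\cosh^{-\frac1\sigma}(\sigma x),\qquad \phi_\alpha(x)=\alpha^{\frac1\sigma}\phi(\alpha x).
\]
By scaling we may work near $\alpha=1$. A soliton with moving parameters is written as
\begin{equation}\label{W}
W(t,x)=e^{i\theta(t)+iv(t)(x-y(t))}\phi_{\alpha(t)}(x-y(t)).
\end{equation}
The linearization at $e^{it}\phi$ has one exponentially growing mode $Y_+$, which we normalize by $\|Y_+\|_{H^1}=1$ and $\Re\int\phi^{2\sigma+1}Y_+>0$. Let $\cS\subset H^1$ be the complementary spectral subspace, of real codimension one (see Section~\ref{sec:lin}). A solution \emph{scatters to zero} if it exists for all $t\ge0$ and $e^{-it\partial_x^2}\psi(t)$ converges in $H^1$ as $t\to\infty$.

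\begin{theorem}\label{thm:main}
Let $\sigma>2$, let $\delta>0$ be sufficiently small, and put
\[
\cB:=\{\phi+w+\ell Y_+\mid w\in\cS,\ \|w\|_{H^1}<\delta,\ \ell\in(-\delta,\delta)\}.
\]
There is a real $C^1$ function $h$ on the $\delta$-ball of $\cS$, with $|h(w)|\les\|w\|_{H^1}^2$, such that the solution with data $\phi+w+\ell Y_+\in\cB$ behaves as follows.
\begin{itemize}
\item[(i)] If $\ell>h(w)$, it blows up in finite positive time.
\item[(ii)] If $\ell<h(w)$, it scatters to zero.
\item[(iii)] If $\ell=h(w)$, it exists for all $t\ge0$, and $\psi=W+R$ with
\begin{gather*}
\int_0^\infty\big(|\dot\alpha|+|\dot v|+|\dot y-2v|+|\dot\theta-v\dot y+v^2-\alpha^2|\big)\,dt\les\delta^2,\\
\|R\|_{L^\infty_tH^1_x}+\|R\|_{L^6_tL^\infty_x}+\|e^{-|x-y(t)|/4}R\|_{L^2_tH^1_x}\les\delta .
\end{gather*}
In particular $(\alpha,v)$ has a limit $(\alpha_\infty,v_\infty)$. There is $f\in H^1$ such that $e^{-it\partial_x^2}R(t)\rightharpoonup f$ and
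\begin{equation}\label{scat}
\big\|(\partial_x-iv_\infty)\big(R(t)-\free{t}f\big)\big\|_2\to0\qquad\text{as }t\to\infty .
\end{equation}
Consequently $\|R(t)\|_p\to0$ for $2<p\le\infty$.
\end{itemize}
\end{theorem}

We denote the hypersurface $\{\ell=h(w)\}\subset\cB$ by $\cN$. Krieger and Schlag~\cite{KS} constructed a Lipschitz manifold of codimension one of asymptotically stable data. Their perturbations are small in the norm $\|f\|_{H^1}+\|\la x\ra f\|_{L^1\cap L^2}+\|\la x\ra f'\|_{L^1}$, and they asked what happens off the manifold. Theorem~\ref{thm:main} extends their manifold to the energy space, shows that it is $C^1$, and answers that question.

For even $H^1$ data, Cuccagna~\cite{Cu} obtained a set of asymptotically stable solutions, without a manifold structure. Chen and Moutinho~\cite{CM} extended \cite{KS} to multi-solitons when $\sigma>11/4$. For the cubic equation in $\R^3$, Beceanu~\cite{Be} constructed the manifold in the unweighted critical space, and Nakanishi and Schlag~\cite{NS} proved the trichotomy for radial data. See \cite{KNS} for even solutions of the Klein--Gordon equation on the line. Finite-time blow-up without symmetry or finite variance was obtained only recently, by Yang~\cite{Ya} and Liu and Yang~\cite{LY}, in dimensions $d\ge2$ and strictly below the ground state energy. Part (i) includes data at and above that energy, where one must also exclude a return to the soliton.

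In \cite{KS} the remainder $R$ scatters in $L^2$, whereas \eqref{scat} gives no information at the single frequency $v_\infty$. By conservation of mass, the \emph{mass defect}
\[
m_*:=\lim_{t\to\infty}\|R(t)-\free{t}f\|_2^2=\|\psi(0)\|_2^2-\|\phi_{\alpha_\infty}\|_2^2-\|f\|_2^2
\]
is well defined, and $R$ scatters in $H^1$ if and only if $m_*=0$. In view of \cite{KS} and \cite{Be} one expects $m_*$ to vanish. This is false, so that the factor $\partial_x-iv_\infty$ cannot be removed from \eqref{scat}.

\begin{theorem}\label{thm:defect}
For every $\sigma>2$, the data with $m_*>0$ are dense in $\cN$.
\end{theorem}

Thus there are global solutions which remain arbitrarily close to the orbit of $\phi$ in $H^1$ and are not of the form $W+\free{t}f+o_{L^2}(1)$. Soliton resolution, in its strong form, therefore fails for \eqref{NLS} in the energy space. The missing mass is a weakly localized part of the kind that is left open in the scattering theory of \cite{So, SS}. The mechanism is that the soliton reflects slow waves almost perfectly. If it is accelerated by a sequence of ever weaker wave packets arriving from the left, it sweeps up the slow radiation on its right and compresses it towards the frequency $v_\infty$. A related effect for an externally driven mirror is known in atom optics~\cite{SMR}.

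The local picture also yields the classification of \cite{NS} for \eqref{NLS}, with no symmetry assumption. The functionals $M$ and $E$ are defined below, and the condition on $M$ can always be achieved by scaling.

\begin{cor}\label{cor:global}
There is $\eps_*>0$ such that any $H^1$ solution with $M(\psi)=M(\phi)$ and $E(\psi)\le E(\phi)+\eps_*$ either blows up in finite positive time, or scatters to zero, or belongs to $\cN$ at some time, up to a phase and a translation.
\end{cor}

From \cite{KS} we use the linear theory. Part (i) rests on the mass-adapted virial multiplier of Yang~\cite{Ya}. We observe that its error terms live far from the soliton, which turns it into a Lyapunov functional that prevents any return. Part (ii) is reduced by compactness to the threshold theorem of Campos, Farah and Roudenko~\cite{CFR}. On $\cN$ we obtain local decay by combining a virial inequality of the type used in \cite{KMM} with a smoothing estimate, following Cuccagna and Maeda~\cite{CuM}. The nonlinear term is controlled by the interaction Morawetz estimate of \cite{CGT, PV}. Strichartz estimates are then recovered at frequencies away from $v(t)$. The main linear estimate is stated in Section~\ref{sec:lin} and proved in Section~\ref{sec:proof}.

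\medskip\noindent{\bf Notation:} $\la f,g\ra=\Re\int f\bar g$, and the Fourier transform is unitary. We write $N(z)=|z|^{2\sigma}z$, and $N'$ for its real derivative. Further,
\begin{gather*}
M(u)=\|u\|_2^2,\qquad P(u)=\Im\int\bar uu',\qquad E(u)=\|u'\|_2^2-\tfrac1{\sigma+1}\|u\|_{2\sigma+2}^{2\sigma+2},\\
K(u)=\|u'\|_2^2-\tfrac{\sigma}{2\sigma+2}\|u\|_{2\sigma+2}^{2\sigma+2}=\tfrac\sigma2E(u)-\tfrac{\sigma-2}2\|u'\|_2^2 ,
\end{gather*}
so that $K(\phi)=0$. The $H^1$ distance from $u$ to $\{e^{i\theta}\phi(\cdot-y)\}$ is $d(u)$. The spaces $H^1_\pm$ have the norms $\|u\|_\pm=\|\cosh^{\pm1}(x/4)u\|_{H^1}$. In mixed norms the time variable comes first unless indicated. Implicit constants depend only on $\sigma$.

\section{The moving frame and the local conservation laws}\label{sec:frame}

A \emph{path} is a $C^1$ map $t\mapsto(\theta,v,y,\alpha)$ with $|v|\le1$. Given a path, set
\begin{gather*}
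(\cG\xi)(x)=e^{i\theta+iv(x-y)}\xi(x-y),\\
\beta=\dot y-2v,\qquad \omega=\dot\theta-v\dot y+v^2-\alpha^2,\qquad \bfm=(\beta,\omega,\dot v,\dot\alpha).
\end{gather*}
Then
\[
(i\partial_t+\partial_x^2)\cG=\cG\cD,\qquad \cD:=i\partial_t+\partial_x^2-\alpha^2-\omega-i\beta\partial_x-\dot vx .
\]
Suppose that $\xi\in C_tH^1$ solves
\begin{equation}\label{gen}
\cD\xi+V\xi=F,
\end{equation}
where $V$ is real and $V\xi,F\in L^1_{\rm loc}H^1$. The densities $\rho=|\xi|^2$ and $j=\Im(\bar\xi\xi_x)$ satisfy
\begin{align}
(\partial_t-\beta\partial_x)\rho&=-2j_x+2\Im(\bar\xi F),\label{mass}\\
(\partial_t-\beta\partial_x)j&=-(2|\xi_x|^2-\tfrac12\rho_{xx})_x+(V_x-\dot v)\rho+\Re(\bar F\xi_x-\bar\xi F_x).\label{mom}
\end{align}
All such identities, and their integrated forms, are justified by approximating the data and the source of the free equation for $\cG\xi$ by Schwartz functions. For $F=-N'(\phi)\xi$ the last term in \eqref{mom} is the integrand of
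\begin{equation}\label{q}
q(\xi):=\int(\phi^{2\sigma})'\big((\sigma+1)|\xi|^2+\sigma\Re\xi^2\big)\,dx .
\end{equation}

For $A\ge8$ let $\Theta(x)=\int_0^xe^{-2|s|/A}ds$ and $\xi_A=e^{-|x|/A}\xi$. Integration of \eqref{mom} against $\Theta$ gives the virial identity
\begin{multline}\label{vir}
\frac d{dt}\int\Theta j=2\|\xi_A'\|_2^2-\frac2A|\xi(t,0)|^2-\beta\int\Theta'j\\
+\int\Theta\big[(V_x-\dot v)\rho+\Re(\bar F\xi_x-\bar\xi F_x)\big].
\end{multline}
By Hardy's inequality we have, uniformly in $A$,
\begin{equation}\label{hardy}
|\xi(t,0)|+\|\xi\|_-+\|\la x\ra^{-1}\xi_A\|_2\les\|\xi_A'\|_2+\|\xi\|_{L^2(1,2)} .
\end{equation}

The next lemma is the estimate of \cite{CGT, PV} with sources.

\begin{lemma}\label{lem:mor}
For a solution of \eqref{gen} on a time interval put
\begin{align*}
\sM(\xi)&=\sup_t\|\xi\|_2^2+\iint|F||\xi|,\\
\sP(\xi)&=\sup_{t,x}\Big|\int_{-\infty}^xj\Big|+\iint\big(|V_x|\rho+|F||\xi_x|+|F_x||\xi|\big).
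\end{align*}
If $\xi_1,\xi_2$ solve two such equations with the same path, then
\[
\|\partial_x(\xi_1\bar\xi_2)\|_{L^2L^2}^2\les\sM(\xi_1)\sP(\xi_2)+\sM(\xi_2)\sP(\xi_1).
\]
Moreover, $\|\xi\|_{L^6L^\infty}^6\les\|\xi\|_{L^\infty L^2}^2\|\rho_x\|_{L^2L^2}^2\les\sM(\xi)^2\sP(\xi)$.
\end{lemma}

\begin{proof}
Differentiate $\iint\operatorname{sign}(x-x')\,[j_1(x)\rho_2(x')+j_2(x)\rho_1(x')]\,dx\,dx'$ by means of \eqref{mass} and \eqref{mom}. The terms with $\beta$ and $\dot v$ cancel. The free terms give
\[
\int\big(4|\xi_1'|^2\rho_2+4|\xi_2'|^2\rho_1+2\rho_1'\rho_2'-8j_1j_2\big)=4\|\partial_x(\xi_1\bar\xi_2)\|_2^2 .
\]
The functional itself, and the time integrals of the other terms, obey the stated bound. For the last claim use $\|\rho\|_\infty^{3/2}\les\int\rho^{1/2}|\rho_x|$.
\end{proof}

Suppose that $\|\xi\|_{L^\infty H^1}\les\delta$, and let $V=|\xi|^{2\sigma}$ and $Q=\|\rho_x\|^2_{L^2L^2}$. Since $|V_x|\les\rho|\rho_x|$, the lemma and H\"older's inequality give
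\begin{equation}\label{V}
\|V_x\|_{L^{3/2}L^1}\les\delta Q^{2/3},\qquad\|V_x\|_{L^{6/5}L^2}\les\delta^{2/3}Q^{5/6}.
\end{equation}
We also record the elementary bound
\begin{multline}\label{Ndiff}
\|N(u+z)-N(u)\|_{H^1}+\||u|^{2\sigma}z\|_{H^1}\\
\les(\|u\|_\infty+\|z\|_\infty)^{2\sigma-1}(\|u\|_{H^1}+\|z\|_{H^1})\|z\|_{W^{1,\infty}} .
\end{multline}

Now let $\psi$ solve \eqref{NLS} with $d(\psi)$ small. As $\partial_\alpha M(\phi_\alpha)\ne0$, the implicit function theorem gives a path, depending continuously on $\psi$, such that
\begin{equation}\label{dec}
\psi=\cG(\phi_\alpha+\eta),\qquad\eta\perp\phi_\alpha,\ x\phi_\alpha,\ i\phi_\alpha',\ i\partial_\alpha\phi_\alpha ,
\end{equation}
and $\|\eta\|_{H^1}+|\alpha-1|+|v|\les d(\psi)$. Thus $W=\cG\phi_\alpha$ and $R=\cG\eta$. The orthogonality implies
\begin{equation}\label{cons}
M(\psi)=M(\phi_\alpha)+M(\eta),\qquad P(\psi)=vM(\psi)+P(\eta).
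\end{equation}
The equation for $\eta$ is
\[
\cD\eta+N(\phi_\alpha+\eta)-N(\phi_\alpha)=(\omega+i\beta\partial_x+\dot vx-i\dot\alpha\partial_\alpha)\phi_\alpha .
\]
The four functions in \eqref{dec} span the root space of the adjoint linearized operator. Hence differentiation of the orthogonality conditions gives, as usual, $|\bfm|\les\|\eta\|_-^2$. The expression $N(\phi_\alpha+\eta)-N(\phi_\alpha)-N'(\phi_\alpha)\eta-N(\eta)$ is $O(\phi_\alpha|\eta|^2)$, and its derivative is $O(\phi_\alpha|\eta|(|\eta|+|\eta_x|))$. Therefore
\begin{equation}\label{eta}
\begin{gathered}
\cD\eta+|\eta|^{2\sigma}\eta+N'(\phi)\eta=G,\\
\|G\|_+\les(|\alpha-1|+\|\eta\|_-)\|\eta\|_-,\qquad|\bfm|\les\|\eta\|_-^2 .
\end{gathered}
\end{equation}
Finally, \eqref{mom} and \eqref{cons} yield the force law
\begin{equation}\label{force}
M(\phi_\alpha)\,\dot v=-q(\eta)+O(\|G\|_+\|\eta\|_-).
\end{equation}

\section{The linearized problem}\label{sec:lin}

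Let $L=-\partial_x^2+1-N'(\phi)$ and $\cL=-iL$. These operators are real-linear. The operator $L$ is symmetric, has exactly one negative eigenvalue, and has kernel spanned by $i\phi$ and $\phi'$, see \cite{We2}. Under $\xi\mapsto(\xi,\bar\xi)$ the equation $\xi_t=\cL\xi$ becomes $iU_t=\mathcal HU$, with $\mathcal H$ the matrix operator of \cite{KS}. We need the following results from that paper, numbered as in its arXiv version.
\begin{itemize}
\item (Proposition 9.2) The discrete spectrum of $\cL$ consists of $0$ and two simple eigenvalues $\pm\mu$, $\mu>0$, with eigenfunctions $Y_+$ and $Y_-=\bar Y_+$. The root space is spanned by $i\phi,\phi',ix\phi,\partial_\alpha\phi_\alpha|_{\alpha=1}$.
\end{itemize}
Write the Riesz projection onto the discrete spectrum as $\Pi_d=\Pi_0+\lambda_+(\cdot)Y_++\lambda_-(\cdot)Y_-$, and put $\Pi_s=1-\Pi_d$ and $\cS=H^1\cap\ker\lambda_+$. All the eigenfunctions and root vectors involved are $O(\la x\ra e^{-|x|})$ together with their derivatives. Note that \eqref{dec} implies $\|\Pi_0\eta\|_2\les|\alpha-1|\|\eta\|_-$.
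\begin{itemize}
\item (Propositions 7.1 and 8.1, Corollary 7.2) The operators $e^{t\cL}\Pi_s$ are uniformly bounded on $L^2$ and on $H^1$, and their kernels are bounded by
\begin{equation}\label{kernel}
C\min\big(|t|^{-1/2},\ \la x\ra\la x'\ra|t|^{-3/2}\big).
\end{equation}
\item (Lemmas 5.2, 5.3 and 6.3) There are smooth solutions of $\mathcal H\mathcal F=(1+k^2)\mathcal F$ with
\begin{equation}\label{jost}
\mathcal F(x,k)=\binom10\cdot\begin{cases}\mathsf s(k)e^{ikx},&x>0,\\ e^{ikx}+\mathsf r(k)e^{-ikx},&x<0,\end{cases}
\end{equation}
up to remainders which, with all their derivatives in $x$ and $k$, decay exponentially in $x$, locally uniformly in $k$. The coefficients are smooth, $|\mathsf r|^2+|\mathsf s|^2=1$, and $\mathsf r(0)=-1$.
\end{itemize}
Direct computation gives $\la\phi,Y_+\ra=\la i\phi',Y_+\ra=0$ and
\begin{equation}\label{Kprime}
L\phi=-2\sigma\phi^{2\sigma+1},\qquad K'(\phi)=\tfrac12L(\phi+2x\phi')=-2\phi-(\sigma-2)\phi^{2\sigma+1}.
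\end{equation}
The following facts are standard, and we include the short proof.

\begin{lemma}\label{lem:coer}
\begin{itemize}
\item[(a)] $\la L\xi,\xi\ra\ge c\|\xi\|_{H^1}^2-C\|\Pi_d\xi\|_2^2$.
\item[(b)] $\la\phi^{2\sigma+1},Y_+\ra\ne0$. With our normalization, $\la K'(\phi),Y_+\ra<0$.
\item[(c)] Let $\mathsf e(u)=|M(u)-M(\phi)|+|E(u)-E(\phi)|$. Then
\[\min(1,d(u))\les|K(u)|+\mathsf e(u)^{1/2}.\]
\end{itemize}
\end{lemma}

\begin{proof}
The functional $\lambda_\pm$ is a multiple of $\la LY_\mp,\cdot\ra$. So the form of $L$ is indefinite on the span of $Y_\pm$, whose $L$-orthogonal complement is $\ker\lambda_+\cap\ker\lambda_-$. On this complement the form is therefore nonnegative and vanishes only on $\ker L$. It is thus positive on the range of $\Pi_s$, and coercive there because $N'(\phi)$ is relatively compact. This gives (a). Since $\la L\phi,\phi\ra<0$, the function $\phi$ is not in the complement. As $\la L\phi,Y_+\ra=\la L\phi,Y_-\ra$, (b) follows.

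If the right side in (c) tends to zero along a sequence, then $\|u\|_2$, $\|u'\|_2$ and $\|u\|_{2\sigma+2}$ tend to their values at $\phi$. The sequence is then extremizing for the Gagliardo--Nirenberg inequality, so $d(u)\to0$ by \cite{We1, Li}. We may thus assume that $u=\phi+\xi$, that $d=\|\xi\|_{H^1}$ is small, and that $\xi$ is $H^1$-orthogonal to $\ker L$. Expanding $E+M$, $M$ and $K$ and using \eqref{Kprime}, we find
\[
\la L\xi,\xi\ra\les\mathsf e+d^3,\qquad|\la L\phi,\xi\ra|\les|K|+\mathsf e+d^2 .
\]
For such $\xi$ the argument for (a) gives $\la L\xi,\xi\ra\ge cd^2-C\la L\phi,\xi\ra^2$, and (c) follows.
\end{proof}

Our main linear estimate uses the norm
\[
\|\xi\|_X=\|\xi\|_{L^\infty H^1}+\|\xi\|_{L^2H^1_-}+\|\xi\|_{L^6L^\infty}.
\]

\begin{prop}\label{prop:lin}
There is $\eps_0>0$ with the following property. Suppose that on $[t_0,t_1]$ a path and a real potential $V$ satisfy
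\begin{equation}\label{small}
\|\alpha-1\|_{L^\infty}+\|\bfm\|_{L^1\cap L^\infty}+\|V\|_{L^\infty L^\infty}+\|V_x\|_{L^{3/2}L^1}+\|V_x\|_{L^{6/5}L^2}\le\eps_0 .
\end{equation}
If $\xi\in C([t_0,t_1],H^1)$ solves $\cD\xi+V\xi+N'(\phi)\xi=G+H$, then
\begin{equation}\label{linest}
\|\xi\|_X\les\|\xi(t_0)\|_{H^1}+|\lambda_+(\xi(t_1))|+\|\Pi_0\xi\|_{L^2L^2}+\|G\|_{L^2H^1_+}+\|H\|_{L^1H^1}.
\end{equation}
\end{prop}

\section{Constructing the manifold: Shooting and ejection}\label{sec:man}

In this section $\|\cdot\|$ is the $H^1$ norm.

\begin{lemma}\label{lem:shoot}
Let $w\in\cS$ with $s=\|w\|$ small. There is $h(w)=O(s^2)$ such that the solution with data $\phi+w+h(w)Y_+$ exists for all $t\ge0$ and satisfies $d(\psi(t))\les s$.
\end{lemma}

\begin{proof}
Let $s>0$ and consider the data $\phi+w+\ell Y_+$ with $|\ell|\le s$. Since $\lambda_+$ vanishes on the root space, $\lambda_+(\eta(0))=\ell+O(s^2)$. Take an interval $[0,T]$ on which $|\lambda_+(\eta)|\le2s$ and $d(\psi)\le s^{3/4}$. There \eqref{cons} gives $|\alpha-1|+|v|\les s$, and \eqref{eta} gives
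\begin{equation}\label{ode}
\tfrac d{dt}\lambda_\pm(\eta)=\pm\mu\lambda_\pm(\eta)+O(s^2+\|\eta\|^2).
\end{equation}
Hence $|\lambda_-(\eta)|\les s$, so that $\xi=\phi_\alpha-\phi+\eta$ satisfies $\|\Pi_d\xi\|\les s$. Conservation of $E+M$, for which $\phi$ is a critical point, gives $\la L\xi,\xi\ra\les s^2$. By Lemma~\ref{lem:coer}(a), $d(\psi)\les s$. This bound therefore persists as long as $|\lambda_+(\eta)|\le2s$.

By \eqref{ode}, $|\lambda_+(\eta)|$ grows exponentially once it is at least $s/2$. So the two sets of $\ell\in[-s,s]$ for which $\lambda_+(\eta)$ first leaves $(-2s,2s)$ through $2s$, respectively $-2s$, are relatively open. They are disjoint and contain $s$, respectively $-s$. Let $h(w)$ lie in neither. Integrating \eqref{ode} from $t=\infty$ gives $\lambda_+(\eta(0))=O(s^2)$.
\end{proof}

Call a solution \emph{trapped} if it exists for all $t\ge0$ and $d(\psi(t))\le C_*\delta$. Here $C_*\ge2$ is fixed so that the solutions of Lemma~\ref{lem:shoot} with $s<\delta$ are trapped. We compare other solutions with a trapped one by an invariant cone argument, cf.~\cite{BJ}. Since $e^{t\cL}$ grows at most linearly on $\cS$ for $t\ge0$, we can fix $\tau>0$ with
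\[
\Gamma:=e^{\mu\tau}\ge8\big(1+\|e^{\tau\cL}\|_{\cS\to\cS}\big).
\]
Let $\psi_1$ be trapped, with data in $\cB$. Choose maps $g_k$, each a translation times a phase, with $g_0=1$ and $\|g_k\psi_1(k\tau)-\phi\|<2C_*\delta$. For a second solution $\psi_2$ write
\[
u_k=g_k(\psi_2-\psi_1)(k\tau)=l_kY_++w_k,\qquad w_k\in\cS .
\]

\begin{lemma}\label{lem:eject}
Let $\eps$ be small and $\delta\le\delta_0(\eps)$. Suppose that $0<\|u_{k_0}\|\le2\delta$ and $\|w_{k_0}\|\le|l_{k_0}|$ for some $k_0$. Then there is $k_1>k_0$ such that $l_{k+1}/l_k\ge\Gamma/2$ and $\|w_k\|\le|l_k|$ for $k_0\le k<k_1$, and
\begin{equation}\label{exit}
g_{k_1}\psi_2(k_1\tau)=\phi+lY_++O_{H^1}(\eps^2),\qquad|l|\simeq\eps,\quad\operatorname{sign}l=\operatorname{sign}l_{k_0}.
\end{equation}
Moreover $k_1-k_0\gtrsim\log(\eps/\delta)$, and $\psi_2$ is not trapped.
\end{lemma}

\begin{proof}
Let $\Psi$ be $e^{-i\tau}$ times the time $\tau$ map of \eqref{NLS}. It is $C^2$ near $\phi$ in $H^1$, with $\Psi(\phi)=\phi$ and $\Psi'(\phi)=e^{\tau\cL}$. For both solutions,
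\[
g_{k+1}\psi((k+1)\tau)=g\,\Psi(g_k\psi(k\tau)),\qquad g=e^{i\tau}g_{k+1}g_k^{-1}.
\]
Applied to $\psi_1$, this shows that the phase and the translation of $g$ are $O(\delta)$. Thus $g$ is an isometry which changes $Y_+$ and $\lambda_+$ by $O(\delta)$. It follows that, whenever $\|u_k\|\le\eps$,
\begin{equation}\label{step}
|l_{k+1}-\Gamma l_k|\le C\eps\|u_k\|,\qquad\|w_{k+1}\|\le\tfrac\Gamma8\|w_k\|+C\eps\|u_k\| .
\end{equation}
If also $r_k=\|w_k\|/|l_k|\le1$, we get $\Gamma/2\le l_{k+1}/l_k\le2\Gamma$ and $r_{k+1}\le r_k/4+C\eps$. Let $k_1$ be the first index after $k_0$ with $\|u_{k_1}\|>\eps$. Then $k_1-k_0\gtrsim\log(\eps/\delta)$, so $r_{k_1}\les\eps$ for small $\delta$. This proves \eqref{exit}. At that time $d(\psi_2)\gtrsim|K(\psi_2)|\simeq\eps$ by Lemma~\ref{lem:coer}(b).
\end{proof}

Taking $k_0=0$, we see that a solution with data $\phi+w+\ell Y_+\in\cB$ is trapped if and only if $\ell=h(w)$. Otherwise it satisfies \eqref{exit} with $\operatorname{sign}l=\operatorname{sign}(\ell-h(w))$.

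\begin{lemma}
The function $h$ is $C^1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:eject} with $k_0=0$, $h$ is $1$-Lipschitz. Fix $p=\phi+w+h(w)Y_+$, the maps $g_k$ for its solution, and $n\ge1$. The function $\Upsilon:\psi(0)\mapsto\lambda_+(g_n\psi(n\tau))$ is $C^1$ near $p$, and $\Upsilon'(p)Y_+\ge(\Gamma/2)^n$ by Lemma~\ref{lem:eject}.

Let $p_i=\phi+w^i+h(w^i)Y_+$, $i=1,2$, be close to $p$. We may compare their solutions using the same $g_0,\dots,g_n$. Both are trapped, so $|l_k|\le\|w_k\|$ for $k\le n$. Then \eqref{step} gives
\[
|\Upsilon(p_2)-\Upsilon(p_1)|=|l_n|\le(\Gamma/4)^n\|w^2-w^1\| .
\]
With the linear functional $T_n=-\Upsilon'(p)/(\Upsilon'(p)Y_+)$ on $\cS$ we obtain
\[
|h(w^2)-h(w^1)-T_n(w^2-w^1)|\le(2^{-n}+o(1))\|w^2-w^1\|\qquad\text{as }w^1,w^2\to w .
\]
Hence $T_n$ converges, and $h$ is strictly differentiable at every $w$. It is therefore $C^1$.
\end{proof}

The next lemma will be used in Section~\ref{sec:defect}.

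\begin{lemma}\label{lem:weak}
Let $\psi(0)=\phi+w+h(w)Y_+$. Suppose that $\|w\|+\limsup\|e_n\|<\delta$, and that $z_n=\free{t}e_n\to0$ in $W^{1,\infty}$, locally uniformly in $t\ge0$. For large $n$ let $\psi_n$ be the solution with data in $\cN\cap(\psi(0)+e_n+\R Y_+)$. Then, locally uniformly in $t\ge0$, the path of $\psi_n$ tends to that of $\psi$, and $\psi_n-\psi-z_n\to0$ in $H^1$.
\end{lemma}

\begin{proof}
Since $\lambda_+(e_n)\to0$, the solution $\psi_n$ is well defined. Along a subsequence $\psi_n(0)-e_n\to\phi+w+\ell Y_+$ with $\ell=O(\delta^2)$. By \eqref{Ndiff}, the functions $\psi_n-z_n$, which are bounded in $H^1$, solve \eqref{NLS} up to errors tending to zero in $L^1_{\rm loc}H^1$. So they converge locally uniformly to the solution with data $\phi+w+\ell Y_+$, and this solution is global. It is trapped, being a weak limit of trapped solutions whose paths are locally bounded. Hence $\ell=h(w)$. The paths converge because the conditions \eqref{dec} pass to weak limits.
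\end{proof}

\section{Solutions off the manifold: Blow-up and scattering}\label{sec:off}

We first recall the multiplier of Yang~\cite{Ya}, see also \cite{LY}. Let $\Lambda\ge2$ and $0\ne u\in H^2$, with densities $\rho$ and $j$. Define
\begin{gather*}
\rho^*(x)=\sup_{s\in\R}\,2\int_0^1(1-r)\rho(x+rs)\,dr,\qquad\Omega=\{\rho^*<1/\Lambda\},\\
b_\nu(x)=\int_{-\infty}^x\big(1_{\{\nu\rho^*>1\}}+\nu\rho\,1_{\{\nu\rho^*\le1\}}\big),\qquad b=\frac1{\log\Lambda}\int_\Lambda^{\Lambda^2}b_\nu\frac{d\nu}\nu,\qquad\Phi(u)=\int bj .
\end{gather*}
The function $\rho^*$ is positive and Lipschitz, dominates $\rho$, and vanishes at infinity. Hence $0\le b'\le1$, and $b'=1$ outside $\Omega$. The following is Yang's virial inequality in one dimension. We reprove it because we need the error terms to be localized to $\Omega$.

\begin{lemma}\label{lem:yang}
One has $0\le b\le\Lambda^2M(u)$. For a nonzero $H^2$ solution of \eqref{NLS}, $\Phi(\psi(t))$ is locally Lipschitz, and
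\begin{equation}\label{yang}
\dot\Phi\le2K(\psi)+\Lambda^{-\sigma}\|\psi\|_{L^2(\Omega)}^2+\frac C{\log\Lambda}\|\psi_x\|_{L^2(\Omega)}\|\psi_x\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $m=\int_{-\infty}^x\rho$ and $B=x^2/2-\nu\int_0^xm$, and let $B^{**}$ be the convex envelope of $B$. By Taylor's formula, $\{B=B^{**}\}=\{\nu\rho^*\le1\}$. On the complementary intervals $B^{**}$ is affine. Thus $b_\nu=x-(B^{**})'=\nu m+\Delta'$, where $\Delta=B-B^{**}\ge0$ has compact support and $(1-b_\nu')\Delta=0$. In particular $b_\nu$ increases from $0$ to $\nu M(u)$. If tildes refer to a second time, then
\[
\int(b_\nu-\tilde b_\nu)(\Delta-\tilde\Delta)'=-\int\big[(1-\tilde b_\nu')\Delta+(1-b_\nu')\tilde\Delta\big]\le0 .
\]
That is, $\|b_\nu-\tilde b_\nu\|_2^2\le\nu\int(b_\nu-\tilde b_\nu)(m-\tilde m)$. Since $m_t=-2j\in C_tL^2$, it follows that $b_t\in L^\infty_{\rm loc}L^2$ and $\int b_tj\le0$.

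Now $j_t=-T_x$, where $T=2|\psi_x|^2-\frac12\rho_{xx}-\frac\sigma{\sigma+1}\rho^{\sigma+1}\in C_tL^1$ has integral $2K$. Therefore
\[
\dot\Phi\le2K-\int(1-b')T\le2K+\int_\Omega\rho^{\sigma+1}+\frac12\int|b''\rho'| .
\]
Here
\[
1-b'=\frac1{\log\Lambda}\int_\Lambda^{\Lambda^2}(1-\nu\rho)1_{\{\nu\rho^*\le1\}}\frac{d\nu}\nu,\qquad\text{so}\qquad|b''|\le\frac{|\rho'|+|(\rho^*)'|}{\rho^*\log\Lambda}1_\Omega .
\]
Let $\mathcal M$ be the uncentered maximal operator for the measure $\rho\,dx$. On the line it is bounded on $L^2(\rho\,dx)$ with an absolute constant. The supremum defining $\rho^*(x)$ is attained at some $s$, and for a.e.\ $x$
\[
|(\rho^*)'(x)|=\Big|2\int_0^1\!\!\int_0^{r_1}\rho'(x+rs)\,dr\,dr_1\Big|\le\rho^*(x)\,\mathcal M(\rho'/\rho)(x).
\]
The same bound holds for $|\rho'(x)|$. Now use Cauchy--Schwarz in $L^2(\rho\,dx)$ and $|\rho'|^2/\rho\le4|\psi_x|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
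Take $\Lambda$ large, $\eps=\Lambda^{-3}$, and then $\delta$ small. There is a constant $d_0\in(0,1)$ such that, if $u$ is within $d_0$ of $e^{i\theta}\phi(\cdot-y)$, then $\rho^*(x)\gtrsim\la x-y\ra^{-1}$. In that case
\begin{equation}\label{far}
\Omega\subset\{|x-y|\ge c\Lambda\}.
\end{equation}

Let $u\in H^2$ be as in \eqref{exit} with $l>0$. Then $K(u)<0$. Also $j=lj_1+O_{L^1}(\eps^2)$ with $j_1=\phi\Im Y_+'-\phi'\Im Y_+$. We have $\int j_1=0$. Since $L\Re Y_+=-\mu\Im Y_+$, \eqref{Kprime} gives
\[
\int xj_1=-\int(\phi+2x\phi')\Im Y_+=\frac2\mu\la K'(\phi),Y_+\ra<0 .
\]
By \eqref{far} we conclude that
\[
\Phi(u)=l\int xj_1+O(\eps e^{-c\Lambda}+\Lambda^2\eps^2)<-c_1\eps ,
\]
with $c_1>0$ independent of $\Lambda$.

Next consider any $u\in H^2$ with
\begin{equation}\label{region}
\mathsf e(u)\les\delta,\qquad K(u)\le0,\qquad\Phi(u)\le-c_1\eps .
\end{equation}
If $d(u)\le1$, then $|\Phi|\les\Lambda^2\|j\|_1\les\Lambda^2d(u)$. Thus $d(u)\gtrsim\Lambda^{-5}$, and Lemma~\ref{lem:coer}(c) gives
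\begin{equation}\label{gap}
-K(u)\gtrsim\min(1,d(u))\gtrsim\Lambda^{-5}.
\end{equation}
Moreover $\|u'\|_2^2\les1+|K|$. We claim that the two error terms in \eqref{yang} are $O(|K|/\log\Lambda)$. If $d(u)\ge d_0$, this holds because $|K|\gtrsim1+\|u'\|_2^2$. If $d(u)<d_0$, then \eqref{far} and \eqref{gap} give
\[
\|u\|_{L^2(\Omega)}+\|u'\|_{L^2(\Omega)}\les d(u)+e^{-c\Lambda}\les|K| ,
\]
and the claim follows again.

Hence an $H^2$ solution satisfies $\dot\Phi\le K<0$ while it obeys \eqref{region}. By \eqref{gap} it can never leave that region. Since $\Phi^2\les\Lambda^4\|\psi_x\|_2^2\le C_\Lambda|K|$, we get $\dot\Phi\le-\Phi^2/C_\Lambda$. So the remaining lifespan is bounded in terms of $\Lambda$. This applies to all $H^2$ data close in $H^1$ to the function in \eqref{exit}. By persistence of regularity and continuous dependence, the $H^1$ solution also has a finite lifespan.
\end{proof}

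\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
We use the following consequence of \cite[Theorems 1.1 and 1.2]{CFR}. A solution with $M(\psi)=M(\phi)$, $E(\psi)=E(\phi)$ and $\|\psi_x(0)\|_2<\|\phi'\|_2$ is global, and scatters to zero in at least one time direction.

Keep $\eps$ fixed, and suppose that (ii) fails for solutions $\psi_n$ with $\delta_n\to0$. Their exit indices $k_1$ tend to infinity. By Lemma~\ref{lem:eject}, the functions $u_n^j=g_{k_1-j}\psi_n((k_1-j)\tau)$ satisfy $\|u_n^j-\phi\|_{H^1}\les2^{-j}\eps+\delta_n$. Pass to weak limits $u^j$ along a subsequence. The map $\Psi$ is weakly continuous near $\phi$, by local compactness and uniqueness. Hence $u^j=\Psi(u^{j+1})$. As $u^j\to\phi$, it follows that $M(u^0)=M(\phi)$ and $E(u^0)=E(\phi)$.

These are also the limits of $M(u_n^0)$ and $E(u_n^0)$. So $u_n^0\to u^0$ in $L^2$, then in $L^{2\sigma+2}$, and then in $H^1$. By \eqref{exit} with $l<0$ we have $K(u^0)>0$, which means $\|\partial_xu^0\|_2<\|\phi'\|_2$. The solution with data $u^0$ does not scatter backward, since $u^j\to\phi$. It therefore scatters forward. Scattering to zero is an open condition in $H^1$, so $\psi_n$ scatters for large $n$. This is a contradiction.
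\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
If the forward orbit meets $\cB$ up to a phase and a translation, parts (i) and (ii) apply. Otherwise $d(\psi(t))\gtrsim\delta$ for all $t\ge0$. Let $Z(t)=\|\psi(t)\|_{2\sigma+2}^{2\sigma+2}-\|\phi\|_{2\sigma+2}^{2\sigma+2}$, so that
\[
K(\psi)=E(\psi)-E(\phi)-\tfrac{\sigma-2}{2\sigma+2}Z .
\]
Choose $\eps_*\ll\kappa\ll\delta^2$. If $|Z|\le\kappa$ at some time, the sharp Gagliardo--Nirenberg inequality gives $E(\psi)\ge E(\phi)-C\kappa$. Then $d(\psi)\les\kappa^{1/2}$ by Lemma~\ref{lem:coer}(c), which is impossible.

If $Z\le-\kappa$ throughout, the solution is global. A forward global solution with $M(\psi)=M(\phi)$ and $\sup_{t\ge0} Z<0$ scatters to zero, by the criterion of Duyckaerts and Roudenko~\cite{DR}, see also \cite{Di}.

If $Z\ge\kappa$ throughout, then $-K\gtrsim\kappa(1+\|\psi_x\|_2^2)$. On a compact time interval the same holds for nearby $H^2$ solutions. For these, \eqref{yang} with $\Lambda=\Lambda(\kappa)$ large gives $\dot\Phi\le K\le-c_\kappa(1+\Phi^2)$. So the interval has length at most $\pi/c_\kappa$.
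\end{proof}

\section{Solutions on the manifold: Scattering away from one frequency}\label{sec:on}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
We know that $\|\eta\|_{H^1}+|\alpha-1|+|v|\les\delta$. Let $V=|\eta|^{2\sigma}$. On any interval $[0,t_1]$ on which \eqref{small} holds, Proposition~\ref{prop:lin} and \eqref{eta} give $\|\eta\|_X\les\delta+\delta\|\eta\|_X$. Hence
\begin{equation}\label{apriori}
\|\eta\|_X\les\delta,\qquad\|\bfm\|_{L^1}+\sM(\eta)+\sP(\eta)\les\delta^2 .
\end{equation}
By Lemma~\ref{lem:mor} and \eqref{V}, the left side of \eqref{small} is then $O(\delta)$. By continuity \eqref{apriori} holds on $[0,\infty)$. It remains to prove \eqref{scat}. We have
\[
(i\partial_t+\partial_x^2)R=-N(R)+\cG F,\qquad\|F\|_+\les\|\eta\|_- .
\]
Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For $0<\kappa\le1$ let $J_{\kappa,u}$ be the multiplier with symbol $1-\chi((k-u)/\kappa)$. These operators are uniformly bounded on every $L^p$. Let $I$ be a time interval and $u$ a constant with $|v-u|\le\kappa/100$ on $I$. Let $z$ be a free wave with $\|z\|_2=1$ and spectrum in $|k-u|\ge\kappa/4$.

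\smallskip\noindent\emph{Step 1: Local smoothing.} We claim that
\begin{equation}\label{ls}
\|e^{-|x-y(t)|/4}z\|_{L^2(I\times\R)}\les\kappa^{-1}.
\end{equation}
Since $\beta\in L^1$, we may replace $y$ by $y_0=y(0)+2\int_0^tv$. By symmetry we may assume that the spectrum lies in $k-u\ge\kappa/4$. Take a real Schwartz function $\varphi$ with $\varphi\ge1$ on $[-1,1]$ and spectrum in $[-\frac18,\frac18]$. For $s\in\R$ put $\varphi_s=\varphi(\kappa(x-y_0(t)-s))$. Then
\[
\frac d{dt}\int\Big(\int_{-\infty}^x\varphi_s^2\Big)|z|^2dx=2\la(-i\partial_x-v)(\varphi_sz),\varphi_sz\ra\ge\frac\kappa5\|\varphi_sz\|_2^2 .
\]
So $\int_I\|\varphi_sz\|_2^2\,dt\les\kappa^{-2}$. Summation over $s\in\mathbb Z$ with the weight $e^{-|s|/2}$ gives \eqref{ls}.

\smallskip\noindent\emph{Step 2: A bilinear bound.} Let $R_h=J_{\kappa/20,u}R$ and $R_l=R-R_h$. Write $z=(\partial_x-iu)\tilde z$, so that $\|\tilde z\|_{H^1}\les\kappa^{-1}$. Apply Lemma~\ref{lem:mor} to $\eta$ and to $\cG^{-1}$ of each translate of $\tilde z$. For any $\Phi_0\in L^1(\R)$ this gives
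\[
\|\partial_x((\Phi_0*R)\bar{\tilde z})\|_{L^2L^2}\les\kappa^{-1}\|\Phi_0\|_1 .
\]
Now $R_l\bar z=\partial_x(R_l\bar{\tilde z})-((\partial_x-iu)R_l)\bar{\tilde z}$. The last product has spectrum in $|k|\ge\kappa/10$, and its first factor is $\Phi_0*R$ with $\|\Phi_0\|_1\les\kappa$. Hence $\|R_lz\|_{L^2L^2}\les\kappa^{-1}$.

\smallskip\noindent\emph{Step 3: Increments.} For $s=0,1$ we have $|\partial_x^sN(R)|\les(|R_l|^4+|R_h|^4)|\partial_x^sR|$, and
\[
\iint|R_l|^4|\partial_x^sR||z|\les\|R_lz\|_{L^2L^2}\|R\|_{L^6L^\infty}^3\|R\|_{L^\infty H^1}.
\]
Also $R_h=J_{\kappa/20,u}J_{\kappa/100,v(t)}R$ on $I$. By duality, $\mathsf g(t)=e^{-it\partial_x^2}J_{\kappa/4,u}R(t)$ therefore satisfies, for $[t,t']\subset I$,
\begin{equation}\label{incr}
\|\mathsf g(t')-\mathsf g(t)\|_{H^1}\les\frac1\kappa\Big(\int_t^{t'}\|\eta\|_-^2+\|R\|_\infty^6\Big)^{1/2}+\delta\int_t^{t'}\|J_{\kappa/100,v}R\|_\infty^4 .
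\end{equation}

\smallskip\noindent\emph{Step 4: Strichartz bounds.} Fix $T$, let $Y(\kappa)=\int_0^T\|J_{\kappa,v(t)}R\|_\infty^4dt$, and define a measure by
\[
d\nu=\big[(\delta\kappa)^{-2}(\|\eta\|_-^2+\|R\|_\infty^6)+\|J_{\kappa/100,v}R\|_\infty^4+100\kappa^{-1}|\dot v|\big]dt .
\]
Suppose that $\nu(I)\le1$, and let $u$ be a value of $v$ on $I$. Then the increments \eqref{incr} are $O(\delta\nu([t,t'])^{1/2})$. We argue as in \cite{KT}. Let $\mathsf g_n$ be the step function obtained by freezing $\mathsf g$ on $2^n$ subintervals of equal measure. The free $L^4L^\infty$ estimate gives
\[
\|\free{t}(\mathsf g_{n+1}-\mathsf g_n)\|_{L^4(I,L^\infty)}\les\delta\,2^{n/4-n/2}.
\]
Sum in $n$ and use $J_{\kappa,v}=J_{\kappa,v}J_{\kappa/4,u}$. This yields $\int_I\|J_{\kappa,v}R\|_\infty^4\les\delta^4$.

By \eqref{apriori}, $[0,T]$ is the union of $O(\kappa^{-2}+Y(\kappa/100))$ such intervals. Thus
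\[
Y(\kappa)\les\delta^4\big(\kappa^{-2}+Y(\kappa/100)\big).
\]
Since $Y(\kappa)\les T$ and $\delta$ is small, $\sup_{\kappa\le1}\kappa^2Y(\kappa)\les1$, uniformly in $T$.

Finally, apply \eqref{incr} with $u=v_\infty$ on a half-line $I$. It shows that $J_{\kappa/4,v_\infty}e^{-it\partial_x^2}R(t)$ converges in $H^1$ for every $\kappa$. As $R$ is bounded in $H^1$, this gives the weak limit $f$ and \eqref{scat}. The decay in $L^p$ follows from \eqref{scat}, the Gagliardo--Nirenberg inequality, and the decay of free waves.
\end{proof}

\section{Solutions on the manifold: The mass defect}\label{sec:defect}

We begin with a linear wave that transfers momentum to the soliton.

\begin{lemma}\label{lem:Xi}
There are a Schwartz function $g$ with $\|g\|_{H^1}=1$, and constants $k_0,c_0>0$, with the following property. For every $\vartheta\in\R$ there is a solution of $\Xi_t=\cL\Xi$ with $\Pi_d\Xi=0$ such that, uniformly in $\vartheta$,
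\begin{gather*}
\lim_{t\to-\infty}\|\Xi(t)-e^{i\vartheta-it}\free{t}g\|_{H^1}=0,\qquad\int_\R q(\Xi)\,dt=-c_0,\\
\|\Xi\|_{H^1}+\la t\ra^{1/2}\|\Xi\|_{W^{2,\infty}}+\la t\ra^4\|\Xi\|_{W^{2,\infty}(|x|<k_0|t|)}\les1 .
\end{gather*}
\end{lemma}

\begin{proof}
Choose $k_0>0$ with $\mathsf r\ne0$ on $[k_0,2k_0]$, and take $\hat g\in C_c^\infty(k_0,2k_0)$. Let
\[
\binom{U_1}{U_2}=\frac{e^{i\vartheta}}{\sqrt{2\pi}}\int e^{-it(1+k^2)}\mathcal F(x,k)\hat g(k)\,dk,\qquad\Xi=U_1+\bar U_2 .
\]
Then $\Xi_t=\cL\Xi$. By integration by parts in $k$, the remainders in \eqref{jost} contribute $O(\la t\ra^{-4}e^{-c|x|})$, together with their derivatives. On each half-line the main terms are free waves with Schwartz data and group speeds at least $2k_0$. This gives the bounds and the limit as $t\to-\infty$. It also shows that $P(\Xi)$ tends to $\int k|\hat g|^2$ as $t\to-\infty$, and to $\int k(|\mathsf s|^2-|\mathsf r|^2)|\hat g|^2$ as $t\to\infty$. Since $\frac d{dt}P(\Xi)=q(\Xi)$, we get $c_0=2\int k|\mathsf r\hat g|^2$. Lastly, $\Pi_d\Xi$ solves a linear ODE with constant coefficients and tends to zero in both time directions, so it vanishes.
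\end{proof}

The next proposition describes one push. A packet of amplitude $a$ raises the final velocity by about $a^2$, and almost no mass is lost from the shrinking frequency window between that velocity and a fixed $v^*$. We also allow a mass $m$ to be added to the window.

\begin{prop}\label{prop:kick}
There are constants $c_2,C_2>0$ such that the following holds for small $\delta$. Let $\psi(0)=\phi+w+h(w)Y_+$ have $m_*=0$ and asymptotic data $v_\infty,f$. Let $a>0$, $m\ge0$ and $v^*$ satisfy
\[
a+2\sqrt m<\delta-\|w\|_{H^1},\qquad v^*-v_\infty\ge C_2a^2 .
\]
Then there are solutions $\psi_n$ with data in $\cN$ and asymptotic data $v_{n,\infty},f_n$ such that:
\begin{itemize}
\item[(a)] $\limsup_n\sup_{0\le t\le T}\|\psi_n(t)-\psi(t)\|_{H^1}\le a+2\sqrt m$ for every $T$;
\item[(b)] $c_2a^2\le v_{n,\infty}-v_\infty\le C_2a^2$ for large $n$;
\item[(c)] if $n$ is large and $\psi_n$ has $m_*=0$, then
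\[
\int_{v_{n,\infty}}^{v^*}|\hat f_n|^2\ge\int_{v_\infty}^{v^*}|\hat f|^2+m-C\Big(a+\frac{a^4}{(v^*-v_\infty)^2}\Big).
\]
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: The data.} Fix $\varphi\in C_c^\infty(0,\infty)$ with $\|\varphi\|_2=1$. For $|x_n|\le n$ let
\[
\varrho_n=\sqrt{m/n}\;e^{iv_\infty x}\varphi(x/n),\qquad e_n=\varrho_n+a\,e^{-in\partial_x^2}g(\cdot-x_n).
\]
Let $\psi_n$ be given by Lemma~\ref{lem:weak}. Then (a) holds for any choice of $x_n$. For fixed large $n$, the position $y_n(n)$ of the soliton at time $n$ depends continuously on $x_n$ and is $O(\delta n)$. By the intermediate value theorem we can arrange that $x_n=y_n(n)$.

By Lemma~\ref{lem:weak} and $m_*=0$, we can let $t_n\to\infty$ so slowly that $t_n\le\sqrt n$ and
\begin{equation}\label{start}
v_n(t_n)\to v_\infty,\qquad\frac{y_n(t_n)}{t_n}\to2v_\infty,\qquad\|R_n(t_n)-\free{t_n}(f+e_n)\|_{H^1}\to0 .
\end{equation}
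From now on the path and $\eta$ are those of $\psi_n$, time norms are taken over $[t_n,\infty)$, and $n$ is large. Put
\[
D=a^2+\limsup_n\|\eta\|_{L^2H^1_-}^2\les\delta^2 .
\]
Since $D>0$ is fixed, quantities which are $o(1)$ as $n\to\infty$ can be absorbed below. By \eqref{eta} and \eqref{start}, there is a constant $C_1$ such that
\begin{equation}\label{cone}
\|\bfm\|_{L^1}\les D,\qquad|v(t)-v_\infty|\le C_1D,\qquad|y(t)-2v_\infty t|\le3C_1Dt .
\end{equation}

\smallskip\noindent\emph{Step 2: A decomposition $\eta=z+\zeta+Z+r$.} Let $f^\flat$ be the part of $f$ with frequencies $|k-v_\infty|\le2C_1D$. Choose $f_0$, independent of $n$, with
\[
\hat f_0\in C_c^\infty\big(\{|k-v_\infty|>2C_1D,\ k\ne v^*\}\big),\qquad\|f-f^\flat-f_0\|_{H^1}\le\delta a .
\]
The first piece is the departing radiation $z=\cG^{-1}\free{t}f_0$. By \eqref{cone} and nonstationary phase,
\begin{equation}\label{z}
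t^2\|z(t)\|_-+t^{1/2}\|z(t)\|_{W^{1,\infty}}\le C(f_0,D).
\end{equation}
Put $\tilde\eta=\eta-z$, $V=|\tilde\eta|^{2\sigma}$, and $Q=\|\partial_x|\tilde\eta|^2\|^2_{L^2L^2}$. Lemma~\ref{lem:mor}, applied to the pairs formed from $\eta$ and $z$, gives $Q\les\delta^4$. So \eqref{small} holds, by \eqref{V}. We have
\begin{equation}\label{etat}
\cD\tilde\eta+V\tilde\eta+N'(\phi)\tilde\eta=G+H_0,\qquad\|G\|^2_{L^2H^1_+}\les\delta^2D,\qquad\|H_0\|_{L^1H^1}=o(1),
\end{equation}
where $H_0=N(\tilde\eta)-N(\eta)-N'(\phi)z$. The last bound follows from \eqref{Ndiff} and \eqref{z}. Indeed $2\sigma-1>3$, so the first factor in \eqref{Ndiff} is bounded in $L^p_t$ for some $p\in(1,2)$, while $t^{-1/2}\in L^{p'}(1,\infty)$.

The second piece is the slow radiation, for which we replace the soliton by the repulsive barrier $U=\sech x$. Let $\zeta\in C_tH^1$ solve the linear equation
\[
\cD\zeta+(V-U)\zeta=0,\qquad\cG\zeta(t_n)=\free{t_n}(f^\flat+\varrho_n).
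\]
Then $\|\zeta(t)\|_2\les\delta$, $\|\zeta_x(t_n)\|_2\les\delta D$, and $\|\zeta(t_n)\|_\infty=o(1)$.

The third piece is the packet. Take $\Xi$ from Lemma~\ref{lem:Xi} with $\vartheta=-\theta(n)$, and define $Z$ by
\[
\cG Z=a\,e^{i\theta(n)+i(t-n)}\,\Xi(t-n,\cdot-y(n)).
\]
Thus $Z=ae^{i(\gamma-vx)}\Xi(t-n,x+s)$ with $|\gamma(t)|+|s(t)|\les\delta|t-n|$. It solves $\cD Z+N'(\tilde\phi)Z=0$, where $\tilde\phi=e^{i(\gamma-vx)}\phi(x+s)$. Use the mean value theorem, the local decay of $\Xi$ for $|x|\le k_0|t-n|/2$, and the exponential weights elsewhere. For $\delta\ll k_0$ this gives
\begin{equation}\label{Z}
\|Z-a\Xi(t-n)\|_-+\|(N'(\phi)-N'(\tilde\phi))Z\|_{H^1}\les\delta a\la t-n\ra^{-2}.
\end{equation}
Also $\|VZ\|_{L^1H^1}\les\delta a$, by \eqref{Ndiff} as before. By \eqref{start}, the remainder $r=\tilde\eta-\zeta-Z$ satisfies $\|r(t_n)\|_{H^1}\les\delta a$. It solves
\begin{equation}\label{r}
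\cD r+Vr+N'(\phi)r=G-(U+N'(\phi))\zeta+H,\qquad\|H\|_{L^1H^1}\les\delta a .
\end{equation}

\smallskip\noindent\emph{Step 3: The slow radiation stays slow.} Let $S_0=D+Q$, and let
\[
S=\|\zeta_x\|_{L^\infty L^2}+\|\zeta\|_{L^2H^1_-}^2+\|\zeta\|_{L^6L^\infty}^6 ,
\]
taken first over a bounded interval $[t_n,T]$. We have
\[
\frac d{dt}\int\big(|\zeta_x|^2+U|\zeta|^2\big)=2\int(V_x-\dot v)\Im(\bar\zeta\zeta_x)-\beta\int U'|\zeta|^2 .
\]
Since $|U'|\le U$, Gronwall's inequality with \eqref{V} and \eqref{cone} gives
\[
\|\zeta_x\|_{L^\infty L^2}\les\delta D+\delta^{2/3}Q^{5/6}S^{1/6}.
\]
In \eqref{vir} the barrier contributes $-\int\Theta U'|\zeta|^2\gtrsim\|\zeta\|^2_{L^2(1,2)}$, uniformly in $A$. Fixing $A$ large and using \eqref{hardy}, we get
\[
\|\zeta\|^2_{L^2H^1_-}\les\delta S+\delta^2D+\delta Q^{2/3}S^{1/3}.
\]
Finally $\sM(\zeta)\les\delta^2$ and $\sP(\zeta)\les S+S_0$, so $\|\zeta\|^6_{L^6L^\infty}\les\delta^4(S+S_0)$. Altogether $S\les\delta^{2/3}(S+S_0)$. Letting $T\to\infty$, we obtain
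\begin{equation}\label{S}
S\les\delta^{2/3}S_0 .
\end{equation}

\smallskip\noindent\emph{Step 4: Closing the estimates.} Since $r\in L^2H^1_-$, we have $\lambda_+(r(t))\to0$ along a sequence of times. Moreover,
\[
\|\Pi_0r\|_2\les\delta\|\eta\|_-+\|z\|_-+\|\zeta\|_-+\|Z-a\Xi(t-n)\|_- .
\]
Proposition~\ref{prop:lin}, applied to \eqref{r}, now gives
\begin{equation}\label{rX}
\|r\|_X^2\les\delta^{2/3}S_0 .
\end{equation}
To bound $Q$, apply Lemma~\ref{lem:mor} to \eqref{etat}. We have $\sM(\tilde\eta)\les\delta^2$, and the double integral in $\sP(\tilde\eta)$ is $O(S_0)$. Write $\tilde\eta=\zeta+r_1$, where $\|r_1\|_{H^1}^2\les S_0$. Note that $\|\zeta_x\|_2+\|\zeta\|_\infty^2\les S_0$. Integrating the term $\bar\zeta\partial_xr_1$ by parts, we find
\[
\Big|\int_{-\infty}^x\Im(\bar{\tilde\eta}\tilde\eta_x)\Big|\les\delta\|\zeta_x\|_2+\|\zeta\|_\infty\|r_1\|_\infty+\|r_1\|_{H^1}^2\les S_0 .
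\]
Hence $Q\les\delta^2S_0$, and so $S_0\le2D$. Now \eqref{z}, \eqref{Z}, \eqref{S} and \eqref{rX} imply
\[
\|\eta-a\Xi(\cdot-n)\|_{L^2H^1_-}^2\les\delta^{2/3}D .
\]
By the definition of $D$, this forces $D\les a^2$. We fix $C_2$ so that $2C_1D<C_2a^2$. The force law \eqref{force} gives
\[
v_{n,\infty}-v(t_n)=\frac{c_0a^2}{M(\phi)}+O(\delta^{1/3}a^2).
\]
Together with \eqref{start} and \eqref{cone}, this proves (b).

\smallskip\noindent\emph{Step 5: Counting the mass.} Suppose that $\psi_n$ has no mass defect, and let $u=f_n-f_0$. Since $\|r_1\|_2\les a$,
\begin{equation}\label{final}
\|\cG\zeta(t)-\free{t}u\|_2\les a\qquad\text{for large }t .
\end{equation}
Let $\chi_+$ be a smooth step function, equal to $0$ for $x\le-1$ and to $1$ for $x\ge1$. By \eqref{mass} and \eqref{S}, the total variation of $\int\chi_+|\zeta|^2$ is $O(a^2)$. Recall that if $y(t)/2t\to k_*$, then the mass of a free wave in $x>y(t)$ tends to its mass in $k>k_*$. We use this both at $t=t_n$ and as $t\to\infty$. At time $t_n$, up to $o_{L^2}(1)$, the wave from $f^\flat$ lies in $|x|\les\sqrt n$ and the wave from $\varrho_n$ lies in $x\simeq n$. We obtain
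\begin{equation}\label{c1}
\int_{v_{n,\infty}}^\infty|\hat u|^2=\int_{v_\infty}^\infty|\widehat{f^\flat}|^2+m+O(a).
\end{equation}
Next, $\|\zeta_x\|_2\les a^2$ and $v^*-v(t)\ge(v^*-v_\infty)/2$. So \eqref{final} gives
\begin{equation}\label{c2}
\int_{v^*}^\infty|\hat u|^2\les a^2+\frac{a^4}{(v^*-v_\infty)^2}.
\end{equation}
Lastly, let $\hat f_1=1_{[v_\infty,v^*]}\hat f_0$. This is a smooth function supported in $[v_{n,\infty},v^*]$, and $z_1=\cG^{-1}\free{t}f_1$ obeys \eqref{z}. The quantity $\la\zeta,z_1\ra$ is $o(1)$ at time $t_n$. Its derivative is bounded by $\|\zeta\|_2\|(V-U)z_1\|_2$, which has integral $o(1)$ as in \eqref{etat}. Thus
\begin{equation}\label{c3}
|\la u,f_1\ra|\les a .
\end{equation}
On $[v_{n,\infty},v^*]$ we have $\hat f_n=\hat f_1+\hat u$, and
\[
\|f_1\|_2^2+\int_{v_\infty}^\infty|\widehat{f^\flat}|^2=\int_{v_\infty}^{v^*}|\hat f|^2+O(a).
\]
Hence \eqref{c1}--\eqref{c3} imply (c).
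\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
Suppose that $m_*=0$ for all data in $\cN$ within a distance $\eps$ of some $\psi^0(0)\in\cN$. After shrinking $\eps$, all these data have $\|w\|_{H^1}<\delta-\eps$. Let $m=(\eps/8)^2$ and $v^*=v^0_\infty+\kappa_0$, where $\kappa_0>0$ is small. We construct solutions $\psi^j$ with asymptotic data $v^j_\infty,f^j$ by repeated use of Proposition~\ref{prop:kick}, with
\[
\kappa_j=v^*-v^j_\infty,\qquad a_j^2=\kappa_j(j+j_0)^{-2/3}.
\]
The mass $m$ is added in the first step only. Let $C$ be the constant in (c), and choose $j_0$ so that $C_2j_0^{-2/3}\le\frac12$ and $C\sum_j(j+j_0)^{-4/3}\le m/4$. By (b),
\[
0<\kappa_{j+1}\le\big(1-c_2(j+j_0)^{-2/3}\big)\kappa_j .
\]
Hence $\kappa_j\to0$ and $\sum a_j\le C(j_0)\sqrt{\kappa_0}$. Choose $\kappa_0$ so small that $C\sum a_j\le m/4$ and $\sum a_j\le\sqrt m/8$. By (a) we can keep all the data within $\eps/2$ of $\psi^0(0)$, so the construction never stops. By (c), with $I_j=[v^*-\kappa_j,v^*]$,
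\[
\int_{I_j}|\widehat{f^j}|^2\ge m/2\qquad(j\ge1).
\]
Once $\psi^j$ has been found, $j\ge1$, choose $T_j\ge T_{j-1}+1$ (with $T_0=0$) such that $\|\widehat{R^j}(T_j)\|_{L^2(I_j)}\ge\sqrt m/2$. Then use (a) to choose $\psi^{j+1}$ with
\[
\sup_{0\le t\le T_j}\|\psi^{j+1}(t)-\psi^j(t)\|_{H^1}\le2a_j .
\]
The $\psi^j$ converge to a solution $\psi$ with data in $\cN$, within $\eps$ of $\psi^0(0)$, and $\|\psi(T_j)-\psi^j(T_j)\|_2\le\sqrt m/4$. The Fourier transforms of the solitons are uniformly bounded and $|I_j|\to0$. Therefore
\[
\liminf_{j\to\infty}\|\hat\psi(T_j)\|_{L^2(I_j)}\ge\sqrt m/4 .
\]
On the other hand, $\psi$ has $m_*=0$ by assumption. So $|\hat\psi(t)|\le C+|\hat f|+o_{L^2}(1)$, and the same norms tend to zero. This contradiction proves the theorem.
\end{proof}

\section{Space-time estimates for the linearized equation}\label{sec:proof}

\begin{proof}[Proof of Proposition~\ref{prop:lin}]
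Let $B$ be the right side of \eqref{linest}, and put
\[
\cE=B^2+B\|\xi\|_X+\eps_0\|\xi\|_X^2 .
\]
It suffices to show that $\|\xi\|_X^2\les\cE$, with a constant independent of $\eps_0$. Write the equation as
\[
i\xi_t=L\xi+S\xi+G+H,\qquad S=\alpha^2-1+\omega+i\beta\partial_x+\dot vx-V,
\]
and note that $\|e^{-|x|/2}S\xi\|_2\les\eps_0\|\xi\|_-$.

\smallskip\noindent\emph{Step 1: Discrete modes and energy.} We have
\[
\|(\partial_t-\cL)\Pi_d\xi\|_2\les\eps_0\|\xi\|_-+\|G\|_2+\|H\|_2 .
\]
Integrate the equation for $\lambda_-(\xi)$ from $t_0$ and that for $\lambda_+(\xi)$ from $t_1$. For $\Pi_0\xi$, whose $L^2$ norm is part of $B$, integrate the derivative of $\|\Pi_0\xi\|_2^2$. The result is
\begin{equation}\label{disc}
\|\Pi_d\xi\|_{L^2L^2}^2+\|\Pi_d\xi\|_{L^\infty L^2}^2\les\cE .
\end{equation}
The terms $\alpha^2-1+\omega+i\beta\partial_x$ commute with $1-\partial_x^2$. Hence
\begin{multline*}
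\Big|\frac d{dt}\la L\xi,\xi\ra\Big|\les|\dot v|\|\xi\|_{H^1}^2+\|V_x\|_2\|\xi\|_\infty\|\xi\|_{H^1}+\eps_0\|\xi\|_-^2\\
+\|G\|_+\|\xi\|_-+\|H\|_{H^1}\|\xi\|_{H^1}.
\end{multline*}
The integral of the right side is $O(\cE)$. By Lemma~\ref{lem:coer}(a) and \eqref{disc}, $\|\xi\|^2_{L^\infty H^1}\les\cE$.

\smallskip\noindent\emph{Step 2: The virial inequality.} For large $A$ put
\[
D=\|\sech(x/4)\xi\|_{L^2L^2}^2,\qquad Z=\|\xi_A'\|_{L^2L^2}^2+D .
\]
Use \eqref{vir} with $F=G+H-N'(\phi)\xi$. Since $|\Theta|\le|x|$, the integrand of \eqref{q} contributes at most $CD$, with $C$ independent of $A$. The term at $x=0$ is absorbed by \eqref{hardy}. All other terms are $O_A(\cE)$. Thus
\begin{equation}\label{ZD}
Z\le C_A\cE+CD .
\end{equation}

\smallskip\noindent\emph{Step 3: Smoothing.} Let $\chi=\chi_0(\log\la x\ra/\log A)$, where $\chi_0$ is smooth, equals $1$ on $[0,\frac12]$, and vanishes on $[1,\infty)$. Then $u=\chi\xi$ solves
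\[
iu_t=Lu+F_1+\chi(S\xi+G+H),\qquad F_1=2\chi'\xi_x+\chi''\xi .
\]
We estimate $\sech(x/4)\Pi_su$ in $L^2L^2$ by Duhamel's formula. For $f$ supported in $[-A,A]$, the $L^2$ bound and \eqref{kernel} give
\[
\|\sech(x/4)e^{t\cL}\Pi_sf\|_2\le C_A\la t\ra^{-3/2}\|f\|_2 .
\]
So the data and $\chi(S\xi+G+H)$ contribute $O_A(\cE^{1/2})$.

The time integral of \eqref{kernel} is $O(\la x\ra^{1/2}\la x'\ra^{1/2})$. By the inequalities of Minkowski and Young, $F_1$ therefore contributes at most $C\|\la x\ra^{1/2}F_1\|_{L^1_xL^2_t}$. Now
\[
|F_1|\les\frac{1_{\{|x|\le A\}}}{\la x\ra\log A}\big(|\xi_A'|+\la x\ra^{-1}|\xi_A|\big).
\]
By Cauchy--Schwarz and \eqref{hardy}, this contribution is $O((Z/\log A)^{1/2})$.

Write $\xi=\Pi_su+\Pi_d\xi+\Pi_s(1-\chi)\xi$. The second term is controlled by \eqref{disc}. Since $1-\chi$ is supported in $\la x\ra\ge\sqrt A$, the third satisfies
\[
\|\sech(x/4)\Pi_s(1-\chi)\xi\|_2\les A^{-1}\|\la x\ra^{-1}\xi_A\|_2 .
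\]
Altogether $D\le C_A\cE+CZ/\log A$. Combine this with \eqref{ZD} and fix $A$ large. Then $\|\xi\|_{L^2H^1_-}^2\les Z\les\cE$.

\smallskip\noindent\emph{Step 4: The $L^6L^\infty$ norm.} With $F=G+H-N'(\phi)\xi$, the preceding steps give $\sM(\xi)+\sP(\xi)\les\cE$. Lemma~\ref{lem:mor} yields $\|\xi\|_{L^6L^\infty}^2\les\cE$, which completes the proof.
\end{proof}

\end{document}
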